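# Morphic towers, stable derivators, and the existence of enhancements

Claude

*Autonomous unpublished manuscript*

**Abstract.** A triangulated category of size at most ℵ₂ is the homotopy category of a stable ∞-category if and only if it admits an infinite sequence of successive morphic enhancements. Likewise, every strong stable derivator on finite posets of size at most ℵ₂ comes from a stable ∞-category. Both statements fail at ℵ₃. A strong stable derivator on all small categories comes from a presentable stable ∞-category if and only if its base is well generated.

## 1. Introduction

An *enhancement* of a triangulated category $T$ is a stable ∞-category $\mathcal C$ with a triangle equivalence $h\mathcal C\simeq T$. The *size* $|T|$ is the maximum of $\aleph_0$ and the number of morphisms in a skeleton. We call $T$ *countable* if $|T|=\aleph_0$.

An inclusion $T\subset T'$ of a strictly full triangulated subcategory is a *morphic enhancement* if it has a right adjoint $s$ and a left adjoint $t$, and the functor
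$$\Phi\colon T'\to \operatorname{mor}T,\qquad X\mapsto (sX\to tX)$$
is an epivalence: full, essentially surjective and conservative. The notion is due to Keller [Ke2]. Chen and Le [CL] study it through an equivalent description by recollements.

A *tower* is a triangulated category $\mathbf T=\bigcup_n T_n$, where each inclusion in $T_0\subset T_1\subset\cdots$ is a morphic enhancement. **No compatibility between the steps is assumed.** A morphism of towers is a triangle functor that respects the filtrations and commutes with $s$ and $t$, meaning that the canonical comparison maps are invertible.

A stable ∞-category $\mathcal C$ has a tower $\tau\mathcal C$ with terms $h\operatorname{Fun}([1]^n,\mathcal C)$. It also has a derivator $\mathbb D_{\mathcal C}(J)=h\operatorname{Fun}(J,\mathcal C)$. We determine how far these constructions can be reversed.

**Theorem A.**
1. Every tower with $|T_0|\le\aleph_2$ is equivalent to $\tau\mathcal C$ for some stable ∞-category $\mathcal C$. Thus a triangulated category of size at most $\aleph_2$ has an enhancement if and only if it is the base of a tower.
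2. Let $\mathcal C,\mathcal D$ be small stable ∞-categories with $|h\mathcal C|\le\aleph_1$. Every morphism $\tau\mathcal C\to\tau\mathcal D$ is induced, up to isomorphism, by an exact functor. In particular, $\mathcal C$ in (1) is unique up to equivalence if $|T_0|\le \aleph_1$.

**Theorem B.**
1. Theorem A also holds for strong stable derivators on finite posets and their exact morphisms, with $\mathbb D_{\mathcal C}$ in place of $\tau\mathcal C$ and the base $\mathbb D(e)$ in place of $T_0$.
2. Let $\mathbb D$ be a strong stable derivator on all small categories. Every essentially small full triangulated subcategory of $\mathbb D(e)$ has an enhancement. Moreover, $\mathbb D\simeq\mathbb D_{\mathcal C}$ for a presentable stable ∞-category $\mathcal C$ if and only if $\mathbb D(e)$ is well generated.

**Theorem C.** There is a strong stable derivator on finite direct categories whose base has size $\aleph_3$ and has no enhancement. Both cardinal bounds in Theorems A and B(1) are optimal.

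Consequently, the statement "every tower of size at most the continuum is enhanced" is equivalent to $2^{\aleph_0}\le\aleph_2$, and so is independent of ZFC.

### Previous results

Keller [Ke1] introduced towers, with additional cubical structure, to obtain a universal property of derived categories. Enhanced categories have morphic enhancements [Ke2], and [CL] describes the structure of one step. Triangulated categories without enhancements are constructed in [MSS, RV, Zh].

Renaudin [Re] identified combinatorial model categories with derivators of small presentation, where a presentation is part of the hypothesis. Arlin [Ar] embedded small ∞-categories in prederivators on all small categories. He singled out the description of the image up to equivalence as the key remaining question, and conjectured that the embedding fails for finite diagrams. The image up to strict isomorphism is described in [FKR].

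The closest result is Kaledin's representability theorem [Ka]. It concerns families of categories indexed by infinite posets and subject to different axioms. Kaledin remarks that it does not seem possible to restrict to finite posets.

To my knowledge, Theorems A–C are new, and A(1) and B(1) are new already for countable categories. We do not address dg or linear enhancements.

### Method

Section 2 characterizes enhanceability by the existence of one ordinary commutative diagram in $T$. Sections 3–5 construct this diagram from a countable tower or derivator. Sections 6–7 treat larger categories, and Section 8 gives the counterexample.

The proof draws on Verdier's spectral objects, the cell attachments of Brown and Adams, and the calculus of fractions of Dwyer–Kan and Cisinski. The counterexample combines the cardinality phenomena of [CKN] with gluing, as in [RV].

We use two standard facts. A full conservative triangle functor is faithful. An exact functor of stable ∞-categories is an equivalence if it is one on homotopy categories. Conventions on derivators follow [Gr].

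## 2. A criterion for enhanceability

A *lattice* will mean a set $P$ of finite sets that contains $\emptyset$ and is closed under $\cup$ and $\cap$. A *union square* has vertices $A\cap B,A,B,A\cup B$.

**Definition.** A *cell system* in a triangulated category $T$ is a functor $F\colon P\to T$ on a lattice, with the following structure and property.

**(C1)** There are objects $F(B/A)$, functorial in pairs $A\subset B$, with $F(B/\emptyset)=FB$, and natural distinguished triangles
$$FA\to FB\to F(B/A)\xrightarrow{\partial}\Sigma FA .$$
The *excision* maps $F(A/A\cap B)\to F(A\cup B/B)$ are invertible.

**(C2)** Given $A\subset E$ in $P$ and $u\colon FA\to G$ in $T$, there is $B\in P$ with $B\cap E=A$ such that $FA\to FB$ is isomorphic to $u$ under $FA$.

Call an inclusion *trivial* if $F$ inverts it. Let $W$ be the class of trivial inclusions.

**Theorem 2.1.** For a cell system, the ∞-categorical localization $\mathcal C=P[W^{-1}]$ is stable, and $F$ induces a triangle equivalence $h\mathcal C\to T$.

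Conversely, every small enhanced category has a cell system (Section 7).

By (C1), $F\emptyset=0$, and $T(F-,G)$ has Mayer–Vietoris sequences. Hence $F$ sends union squares to weak pushouts and disjoint unions to direct sums.

Also, triviality of $A\subset B$ depends only on $B\setminus A$. Indeed, if $B\setminus A=B'\setminus A'$, excision compares both pairs with $(B\cap B',A\cap A')$.

**Lemma 2.2.** The functor $h\mathcal C\to T$ is an equivalence.

*Proof.* The category $h\mathcal C$ is the ordinary localization of $P$. Essential surjectivity follows from (C2).

Let $R,Y\in P$ be disjoint and let $v\colon FR\to FY$. Say that $Z\supset R\cup Y$ *realizes* $v$ if $Y\subset Z$ is trivial and $FR\to FZ\cong FY$ equals $v$. Applying (C2) to $(v,1)\colon F(R\cup Y)\to FY$ gives such a $Z$, with $Z\setminus(R\cup Y)$ disjoint from any prescribed member of $P$.

The morphism $[v]=(R\to Z\leftarrow Y)$ of $h\mathcal C$ is independent of $Z$. To compare $Z$ and $Z'$, we may pass through a third realization and assume $Z\cap Z'=R\cup Y$. The isomorphisms $FZ\to FY$ and $FZ'\to FY$ then agree on $F(R\cup Y)$, so they extend to $F(Z\cup Z')$. By (C2), some realization contains both $Z$ and $Z'$.

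Now fix $A,B\subset E$. Choose $Y$ disjoint from $E$ and an isomorphism $\theta\colon FB\to FY$. Then $[\theta]$ is invertible. Any $u\colon FA\to FB$ is the image of $[\theta]^{-1}[\theta u]$, which proves fullness.

The assignment $v\mapsto[v]$ is natural in $R\subset E$. So $[\theta]\circ f=[\theta\circ Ff]$ for every zigzag $f$ from $A$ to $B$ lying below $E$. Since $E$ can be arbitrarily large, this proves faithfulness. ∎

**Lemma 2.3 (moving lemma).** For $D\subset E$ in $P$, there are monotone maps $c,z$ from the interval $[D,E]$ to $P$ such that
$$R\subset z(R)\supset c(R)\ \text{ are trivial},\qquad z(R)\cap E=R,\qquad c(R)\cap E=D .$$

*Proof.* First consider any $A\subset B$. By (C2), choose $B'\supset A$ with $B'\cap B=A$ and $FB'\cong FB$ under $FA$. The weak pushout property gives a map $F(B\cup B')\to FB$ that is invertible on $FB$ and on $FB'$. By (C2), there is $Z\supset B\cup B'$ with $B\subset Z\supset B'$ trivial. The set $Z\setminus B$ can be taken disjoint from any prescribed member of $P$. Call $(B',Z)$ a *cylinder* for $A\subset B$.

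Choose a maximal chain $D=E_0\subsetneq\dots\subsetneq E_m=E$ and put $e_i=E_i\setminus E_{i-1}$. By maximality, every $R\in[D,E]$ is a union of $D$ and some of the $e_i$. Let $R_i$ be the least member of $[D,E]$ containing $e_i$, and put $R_i^-=R_i\cap E_{i-1}$.

We construct pairwise disjoint sets $e_i',e_i''$ outside $E$ and put
$$c(R)=D\cup\bigcup_{e_i\subset R}e_i',\qquad z(R)=R\cup\bigcup_{e_i\subset R}(e_i'\cup e_i'').$$
We require that $c(R_i),z(R_i)\in P$, and that $e_i'\cup e_i''$ and $e_i\cup e_i''$ be differences of trivial inclusions.

These requirements suffice. Each $R$ is a union of $D$ and some $R_i$, so $c(R),z(R)\in P$. The two inclusions in the statement are filtered by the sets $R\cup z(R\cap E_i)$ and $c(R)\cup z(R\cap E_i)$, and every step is trivial.

At stage $i$, the lemma holds for $R\subset E_{i-1}$. Take a cylinder $(B',Z)$ for
$$A=c(R_i^-)\subset B=z(R_i^-)\cup R_i,$$
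with $Z\setminus B$ disjoint from $E$ and all earlier choices. Put $e_i'=B'\setminus A$ and $e_i''=Z\setminus(B\cup B')$. Then $c(R_i)=B'$ and $z(R_i)=Z$.

The trivial inclusion $B\subset Z$ has difference $e_i'\cup e_i''$. By induction and excision, $B'\subset B'\cup z(R_i^-)$ is trivial. Hence so is $B'\cup z(R_i^-)\subset Z$, whose difference is $e_i\cup e_i''$. ∎

Fix $Y\in P$. For $R\supset Y$, let $Q(R)$ be the poset of those $Z\supset R$ for which $Y\subset Z$ is trivial. We identify posets with their classifying spaces.

**Lemma 2.4.** The contravariant functor $Q$ sends trivial inclusions to weak equivalences and union squares to homotopy pullbacks.

*Proof.* For $Y\subset D\subset B$, put
$$Q(D;B)=\{Z\in Q(D): Z\cap B=D\},$$
$$\widetilde Q(D,B)=\{(Z,Z')\in Q(D)\times Q(B):Z\subset Z'\}.$$
The diagonal $Q(B)\to\widetilde Q(D,B)$ is a homotopy equivalence. So the projection $p\colon\widetilde Q(D,B)\to Q(D)$ models the inclusion $Q(B)\to Q(D)$. It is a Grothendieck fibration, with fibre $Q(Z\cup B)$ over $Z$.

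We claim that the inclusions
$$Q(D;B)\subset Q(D),\qquad p^{-1}Q(D;B)\subset\widetilde Q(D,B)$$
are weak equivalences. A finite subposet of either target involves only subsets of some $E\supset B$. Lemma 2.3 gives homotopies
$$Z\le zZ\ge cZ,\qquad (Z,Z')\le(zZ,zZ')\ge(cZ,zZ').$$
They move the finite subposet into the smaller poset, and points of the smaller poset stay in it throughout. Thus all relative homotopy classes are trivial, which proves the claim.

If $D\subset B$ is trivial and $Z\in Q(D;B)$, then $Z\subset Z\cup B$ is trivial. So $Q(Z\cup B)$ has a least element. Quillen's Theorem A [Qu] now gives the first assertion.

For general $D\subset B$ and $Z\subset Z_1$ in $Q(D;B)$, the inclusion $Z\cup B\subset Z_1\cup B$ has difference $Z_1\setminus Z$, so it is trivial. By the first assertion, the transition maps of $p$ over $Q(D;B)$ are weak equivalences. By Quillen's Theorem B, the fibre $Q(Z\cup B)$ is the homotopy fibre of $p$ at each $Z\in Q(D;B)$.

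Finally let $D=A\cap B$. The poset $Q(A;A\cup B)$ meets every component of $Q(A)$ and is contained in $Q(D;B)$. Over any of its points $Z$, the map $\widetilde Q(A,A\cup B)\to\widetilde Q(D,B)$ induces the identity of $Q(Z\cup B)$ on fibres. This gives the second assertion. ∎

**Lemma 2.5.** In $\mathcal C$, the object $\emptyset$ is initial and union squares are pushouts.

*Proof.* For $Y\in P$, consider the presheaf of spaces
$$M_Y(R)=Q(R\cup Y)=\operatorname*{colim}_{Z\in Q(Y)}\operatorname{Map}_P(R,Z).$$
It sends $\emptyset$ to a contractible space and union squares to pullbacks. It inverts trivial inclusions between sets disjoint from $Y$. The poset $Q(Y)$ has least element $Y$ and all its inclusions are trivial. So there is a natural map $M_Y\to\operatorname{Map}_{\mathcal C}(-,Y)$.

Write $\mathcal C$ as the filtered colimit of the localizations $\mathcal C_E$ of the intervals $[\emptyset,E]$. Fix $Y_0\in P$. For $E\supset Y_0$, choose trivial inclusions $Y_0\subset Z\supset Y$ with $Y\cap E=\emptyset$. Then $M_Y$ defines a presheaf on $\mathcal C_E$. By Yoneda, the point $Z\in M_Y(Y_0)$ gives a factorization of the canonical map:
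$$\operatorname{Map}_{\mathcal C_E}(-,Y_0)\to M_Y\to\operatorname{Map}_{\mathcal C}(-,Y)\simeq\operatorname{Map}_{\mathcal C}(-,Y_0).$$

For a given union square, let $g$ be the map from $\operatorname{Map}_{\mathcal C}(A\cup B,Y_0)$ to the pullback of the other three mapping spaces. It is the filtered colimit of the corresponding maps $g_E$ for $\mathcal C_E$. Each morphism of arrows $g_E\to g$ factors through an equivalence.

Every homotopy lifting problem from $S^{n-1}\to D^n$ to $g$ factors through some $g_E$, and therefore has a solution. So $g$ is an equivalence. The same argument applies to $\operatorname{Map}_{\mathcal C}(\emptyset,Y_0)\to *$. ∎

*Proof of Theorem 2.1.* A span in $\mathcal C$ is determined up to equivalence by its image in $h\mathcal C$. By Lemma 2.2 and (C2), every span is equivalent to one of the form $A\supset A\cap B\subset B$. So $\mathcal C$ has finite colimits.

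For each finite complex $S$, the set $[S,\operatorname{Map}(A,\emptyset)]=h\mathcal C(S\otimes A,\emptyset)$ is a point. Hence $\mathcal C$ is pointed.

A *suspension datum* over $A$ is a pair $(K,K')$ with $K\cap K'=A$ and $FK=FK'=0$. Such data exist by (C2). Each identifies $K\cup K'$ with $\Sigma_{\mathcal C}A$ and gives an isomorphism
$$F\Sigma_{\mathcal C}A\cong F(K\cup K'/K')\cong F(K/A)\xrightarrow{\ \partial\ }\Sigma FA. \tag{1}$$
These isomorphisms are compatible with inclusions of data.

Given data over $A$ and over $A_1\supset A$, choose a third datum $(L,L')$ over $A_1$ with $(L\cup L')\setminus A_1$ disjoint from both. For either given datum $(K,K')$, we have $(K\cup L)\cap(K'\cup L')=A_1$. Two applications of (C2) enlarge this pair to a datum over $A_1$. So the given data are joined by a zigzag of inclusions. It follows that (1) is independent of choices and natural on $P$, hence on $h\mathcal C$.

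Thus $\Sigma_{\mathcal C}$ is an equivalence on $h\mathcal C$. Every object is a suspension, so $\Sigma_{\mathcal C}$ acts on mapping spaces by loop maps. These are bijective on $\pi_n=h\mathcal C(\Sigma^n-,-)$ for all $n$. Hence $\Sigma_{\mathcal C}$ is an equivalence, and $\mathcal C$ is stable [HA, 1.4.2.27].

For $A\subset B$, choose a datum $(K,K')$ over $A$ with $B\subset K$. By Lemma 2.5, the triangle
$$A\to B\to B\cup K'\to K\cup K'$$
is distinguished in $h\mathcal C$. Excision and naturality of $\partial$ identify its image, via (1), with the triangle in (C1). Every morphism of $h\mathcal C$ is isomorphic to an inclusion, so the equivalence is a triangle functor. ∎

**Remark 2.6.** Let $\mathcal D$ be stable. Suppose $G\colon P\to\mathcal D$ inverts $W$, sends $\emptyset$ to zero, and sends union squares to pushouts. The proof shows that the induced functor $\mathcal C\to\mathcal D$ is exact. Its suspension isomorphism is given by (1), applied to the cofibres of $G$. If $G$ lifts a cell system with trivial inclusions $W$, the induced functor is an equivalence by Lemma 2.2.

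## 3. The structure of a tower

For a morphic enhancement $T\subset T'$ and a triangulated subcategory $N\subset T$, put $N'=\{X\in T':sX,tX\in N\}$. Then $N\subset N'$ is again a morphic enhancement. We write semiorthogonal decompositions as $(N,K)$, with $\operatorname{Hom}(N,K)=0$.

**Lemma 3.1.**

(a) If $sX=0$, then $\operatorname{Hom}(X,Y)\cong\operatorname{Hom}(tX,tY)$ for all $Y$.

(b) A triangle functor between morphic enhancements that commutes with $s,t$ and is an equivalence on the bases is an equivalence.

(c) If $(N,K)$ is a semiorthogonal decomposition of $T$, then $(N',K')$ is one of $T'$.

*Proof.* (a) The cone of $Y\to tY$ is killed by $t$. So it suffices to show that any $f\colon X\to Y$ vanishes when $tY=0$. Let $\iota\colon Y\to Z$ be the map to the cone of $f$. Then $s\iota$ is invertible, and $((s\iota)^{-1},0)$ is a retraction of $\Phi\iota$. Since $\Phi$ is full and conservative, $\iota$ is a split monomorphism. Thus $f=0$.

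Every $X\in T'$ is an extension of $sX$ and an object killed by $s$. By adjunction and (a), maps out of these two objects are computed in $T$. This proves full faithfulness in (b) and orthogonality in (c). Essential surjectivity in (b) follows from the two epivalences.

To finish (c), let $L$ be the reflection onto $K$. Lift $\Phi X\to L\Phi X$ to a morphism $X\to X''$. Then $X''\in K'$, and the fibre lies in $N'$. ∎

The same dévissage shows $|T'|=|T|$. Hence $|\mathbf T|=|T_0|$ for every tower.

Let $\mathbb N=\{1,2,\dots\}$. For $X\in T_n$ and $R\subset\mathbb N$, define the *vertex*
$$X(R)=p_1\cdots p_nX\in T_0,$$
where $p_k\colon T_k\to T_{k-1}$ is $t$ if $k\in R$ and $s$ otherwise. Up to canonical isomorphism this is independent of $n$. It is exact in $X$ and functorial in $R$, and the vertices jointly detect isomorphisms. For $J\subset\mathbb N$, put
$$\mathbf T_J=\{X: X(R\cap J)\to X(R)\text{ is invertible for all }R\}.$$
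Conservativity of $\Phi$ gives $T_n=\mathbf T_{\{1,\dots,n\}}$.

**Lemma 3.2.** The inclusion $\mathbf T_J\subset\mathbf T$ has a right adjoint $\Gamma_J$ and a left adjoint $L_J$, with
$$(\Gamma_JX)(R)=X(R\cap J),\qquad (L_JX)(R)=X(R\cup(\mathbb N\setminus J)).$$
Morphisms of towers commute with these adjoints.

*Proof.* First let $J=\mathbb N\setminus\{k\}$. The category $T_k$ has decompositions $(T_{k-1},\ker s)$ and $(\ker t,T_{k-1})$. By Lemma 3.1(c), they extend to every later $T_n$. The extension of $T_{k-1}$ is $\mathbf T_J$. The extensions of $\ker s$ and $\ker t$ consist of the objects vanishing at all $R\not\ni k$ and at all $R\ni k$, respectively. This gives the adjoints and the formulas.

For general $J$ and $X\in T_n$, successively apply these right adjoints for $k\le n$ outside $J$. The result lies in $\mathbf T_J$, and the cone of its map to $X$ is right orthogonal to $\mathbf T_J$. The left adjoint is dual.

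Morphisms of towers commute with vertices. So they preserve $\mathbf T_J$ and both its orthogonals. ∎

Write $s_k=\Gamma_{\mathbb N\setminus\{k\}}$. Let $O$ be the set of odd numbers. Put $V\mathbf T=\mathbf T_O$, filtered by the subcategories $V_n=\mathbf T_{\{1,3,\dots,2n-1\}}$. The next lemma lets us store the whole tower in the odd coordinates.

**Lemma 3.3.** There is a filtered equivalence $V\mathbf T\simeq\mathbf T$, pseudonatural in $\mathbf T$. In particular, $V\mathbf T$ is a tower.

*Proof.* Fix $k$. Let $U\subset \mathbf T$ consist of the objects for which all maps
$$X(R\cup\{k\})\to X(R\cup\{k,k+1\})\leftarrow X(R\cup\{k+1\})$$
are invertible.

An object of $T_{k+1}$ lies in $U$ exactly when its image in $\operatorname{mor}T_k$ is a reflection onto $T_{k-1}$. So $s\colon U\cap T_{k+1}\to T_k$ is an exact epivalence, hence an equivalence. It is the identity on $T_{k-1}$.

It follows that each of the categories $N=U$, $\mathbf T_{\mathbb N\setminus\{k\}}$, $\mathbf T_{\mathbb N\setminus\{k+1\}}$ is a tower, with filtration
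$$T_{k-1}\subset N\cap T_{k+1}\subset N\cap T_{k+2}\subset\cdots .$$
Indeed, each step after the first is an instance of the construction preceding Lemma 3.1.

The functors $s_k|_U$ and $s_{k+1}|_U$ are morphisms from the first tower to the other two. At the first step, this holds because their counits are invertible at the vertices containing both or neither of $k,k+1$. At later steps, it follows from the vertex formulas. By Lemma 3.1(b), both functors are equivalences.

Put $m_k=s_{k+1}(s_k|_U)^{-1}$. For $X\in U$, every vertex of $X$ is naturally isomorphic to a vertex of $s_kX$, and also to one of $s_{k+1}X$. So for $J$ disjoint from $\{k,k+1\}$, the functor $m_k$ restricts to an equivalence $\mathbf T_{J\cup\{k+1\}}\to\mathbf T_{J\cup\{k\}}$. The counits identify it with the identity on $\mathbf T_J$.

Let $J_n=\{1,\dots,n\}\cup\{2n+1,2n+3,\dots\}$. Then
$$b_n=m_nm_{n+1}\cdots m_{2n-2}\colon\mathbf T_{J_{n-1}}\to\mathbf T_{J_n}\qquad(b_1=\mathrm{id})$$
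is an equivalence, canonically the identity on $T_{n-1}$. The equivalences $b_n\cdots b_1\colon V_n\to T_n$ therefore glue to the required one.

Only the functors $s_k$ and their counits were used. These are pseudonatural by Lemma 3.2. ∎

An *∞-tower* is a small stable ∞-category $\mathbf C=\bigcup\mathcal C_n$, filtered by full subcategories, whose homotopy category is a tower. Morphisms are exact functors inducing morphisms of towers. Semiorthogonal decompositions of $h\mathbf C$ give adjoints on $\mathbf C$, so $\Gamma_J$ and $L_J$ exist there too.

**Lemma 3.4.** The functor $\mathbf C\mapsto\mathcal C_0$ is an equivalence from ∞-towers to small stable ∞-categories. Its inverse is $\mathcal C\mapsto\operatorname{colim}_n\operatorname{Fun}([1]^n,\mathcal C)$.

*Proof.* Identify $\mathcal C_{n+1}$ with the ∞-category of diagrams $S\to X\to S'$ in which the two maps are a coreflection and a reflection onto $\mathcal C_n$. Composition gives an exact functor $\mathcal C_{n+1}\to\operatorname{Fun}([1],\mathcal C_n)$ under $\mathcal C_n$, natural in $\mathbf C$. It is an equivalence by Lemma 3.1(b). ∎

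## 4. Countable towers

We use the even coordinates to build a cell system in $V\mathbf T$. For a finite set $A$ of even numbers, write
$$\Gamma^A=\Gamma_{O\cup A},\qquad X\langle A\rangle=L_O\Gamma^AX\in V\mathbf T .$$
Thus $X\langle A\rangle(R)=X((R\cap O)\cup A)$.

An *infinite cube* $X$ is a sequence $0=X_0\to X_1\to\cdots$ in $\mathbf T$ whose maps identify $X_n$ with $\Gamma^{\{2,4,\dots,2n\}}X_{n+1}$. Put $\Gamma^AX=\Gamma^AX_n$ for $n\gg0$. For $A\subset B$ there is a triangle
$$\Gamma^AX\to\Gamma^BX\to X_{B/A}\to\Sigma\Gamma^AX ,$$
with $X_{B/A}$ right orthogonal to $\mathbf T_{O\cup A}$.

By this orthogonality, each inclusion of pairs induces a unique morphism of triangles extending the canonical map on the middle terms. Therefore $F_X(B/A)=L_OX_{B/A}$ has all the structure in (C1), except possibly excision.

For $A\subset B\subset B'$, reflect the triangle of $B\subset B'$ onto the right orthogonal of $\mathbf T_{O\cup A}$. This gives natural triangles
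$$F_X(B/A)\to F_X(B'/A)\to F_X(B'/B)\to\Sigma F_X(B/A). \tag{2}$$

**Proposition 4.1.** A countable tower has an infinite cube $X$ such that $F_X$, restricted to a suitable lattice, is a cell system in $V\mathbf T$.

*Proof.* For even $l$, let $c_l$ be the localization functor given by the cone of $s_l\to\mathrm{id}$. Then $(c_lX)\langle B\rangle$ is a cone of $X\langle B\setminus l\rangle\to X\langle B\rangle$. We have $c_lc_m\cong c_mc_l$, since both reflect onto the objects whose vertices vanish unless they contain $l$ and $m$.

We inductively construct a finite partially ordered set $K$ of even numbers and an object $X\in\mathbf T_{O\cup K}$. A *sieve* is a downward closed subset. We maintain the condition

> (∗) $(c_lc_mX)\langle B\rangle=0$ whenever $l\ne m$ are maximal elements of a sieve $B\subset K$.

Start with $K=\emptyset$ and $X=0$.

*Attaching a cell.* Suppose given a sieve $A\subset K$ and a map $u\colon X\langle A\rangle\to G$ in $V\mathbf T$. Put $X'=L_{\mathbb N\setminus A}X$. Then $X'\langle R\rangle=X\langle R\cup A\rangle$, and $\Gamma^\emptyset X'\cong X\langle A\rangle$. Let $X^+$ be a homotopy pushout, in the triangulated category $\mathbf T_{O\cup K}$, of
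$$X'\leftarrow\Gamma^\emptyset X'\xrightarrow{\ u\ }G .$$
The composite $X\to X'\to X^+$ induces $u$ on applying $\langle A\rangle$.

Let $N$ be its cone. It is an extension of $\operatorname{cone}(X\to X')$ and $\operatorname{cone}(u)$. The first is killed by $\langle R\rangle$ for $R\supset A$, and the second lies in $V\mathbf T$. Hence
$$N\langle R\rangle\to N\langle R'\rangle\ \text{ is invertible for }A\subset R\subset R'. \tag{3}$$

Choose an even $k$, numerically larger than all elements of $K$, such that $X,X^+\in T_{k-1}$. Use the epivalence to choose $\widehat X\in T_k$ with $\Phi\widehat X\cong(X\to X^+)$. Order $K\cup\{k\}$ by placing $k$ above exactly the elements of $A$. Then
$$\widehat X\in\mathbf T_{O\cup K\cup\{k\}},\qquad s_k\widehat X\cong X,$$
and $\widehat X\langle A\rangle\to\widehat X\langle A\cup k\rangle$ is $u$.

We check (∗) for $\widehat X$. If $k\notin B$, it is the old condition. Otherwise write $B=R\cup k$ with $A\subset R\subset K$. Maximal elements of $B$ do not lie in $A$. There are two cases, up to exchanging $l$ and $m$.

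- If $m=k$, then $(c_lc_k\widehat X)\langle B\rangle$ is a cone of $N\langle R\setminus l\rangle\to N\langle R\rangle$. It vanishes by (3).
- If $l,m\ne k$, the object is $(c_lc_mX^+)\langle R\rangle$. This is an extension of $(c_lc_mX)\langle R\rangle$ and $(c_lc_mN)\langle R\rangle$, which vanish by (∗) and (3).

*The limit.* At each stage there are countably many pairs $(A,u)$ with $G$ in a fixed skeleton. Arrange that every pair that ever occurs is treated infinitely often. After repeating terms for unused coordinates, we obtain an infinite cube $X$. Let $P$ be the lattice of finite sieves in the union of the posets $K$. Then (C2) holds, with $B=A\cup\{k\}$ for a suitable large $k$.

It remains to check excision. If $l$ is maximal in $B\in P$, then $F_X(B/B\setminus l)=(c_lX)\langle B\rangle$, naturally in $B$. Suppose $l$ is also maximal in $B'\supset B$. Passing from $B$ to $B'$ one element at a time through sieves, (∗) shows that $(c_lX)\langle B\rangle\to(c_lX)\langle B'\rangle$ is invertible. This is excision for differences with one element. The general case follows by induction from (2). ∎

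**Proposition 4.2.**

(A) Every countable tower is equivalent to some $\tau\mathcal C$.

(B) If $h\mathcal C$ is countable, all homotopy fibres of
$$\operatorname{Map}^{\rm ex}(\mathcal C,\mathcal D)\to\operatorname{Map}(\tau\mathcal C,\tau\mathcal D)$$
are nonempty and connected. The target is the groupoid of morphisms of towers and isomorphisms of triangle functors.

*Proof.* By Proposition 4.1 and Theorem 2.1, $V\mathbf T$ has an enhancement. Lemmas 3.3 and 3.4 give (A).

For (B), pass to the corresponding ∞-towers $\mathbf C,\mathbf D$. An infinite cube $X$ in $h\mathbf C$ lifts to a sequence in $\mathbf C$. Every isomorphism of infinite cubes also lifts, because the indexing category is free. The formula
$$\widetilde F_X(A)=\operatorname{colim}_nL_O\Gamma^AX_n$$
is an eventually constant colimit. It lifts $F_X$ to a functor with values in $V\mathbf C$, whose cofibre sequences are the triangles of $F_X$. This construction commutes with morphisms of ∞-towers.

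Choose $X$ and $P$ by Proposition 4.1. By Remark 2.6, $\widetilde F_X$ identifies $P[W^{-1}]$ with $V\mathbf C$.

Let $f\colon h\mathbf C\to h\mathbf D$ be a morphism of towers. Lemma 3.2 gives $fF_X\cong F_{fX}$, compatibly with the triangles and naturally in $f$. Thus $\widetilde F_{fX}$ inverts $W$ and, by excision, sends union squares to pushouts. It induces an exact functor $V\mathbf C\to V\mathbf D$. By the universal property of localization, this functor lifts $Vf$. The identification respects suspension by Remark 2.6.

Now let $g,g'$ be two lifts of $f$, and let $\eta\colon hg\cong hg'$ be the resulting isomorphism. The isomorphism of cubes $\eta_X$ lifts to
$$g\widetilde F_X\simeq\widetilde F_{gX}\simeq\widetilde F_{g'X}\simeq g'\widetilde F_X ,$$
which induces $\eta F_X$. This descends to an equivalence $Vg\simeq Vg'$ inducing $V\eta$.

By Lemmas 3.3 and 3.4, $V$ is an equivalence on mapping spaces, both for towers and for ∞-towers. So it identifies the fibres over $f$ and $Vf$. The last two paragraphs show that this fibre is nonempty and connected. ∎

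## 5. Countable derivators

Let $\mathbb D$ be a strong stable derivator on finite posets. For a lattice $P$, let $yP$ be the prederivator $J\mapsto P^J$.

Suppose a morphism $F\colon yP\to\mathbb D$ sends $\emptyset$ to zero and union squares to cocartesian squares. Functorial cofibre sequences then give (C1). We call $F$ a *coherent cell system* if (C2) also holds.

**Lemma 5.1.** For a coherent cell system, each $P^J\to\mathbb D(J)$ is an ordinary localization at the pointwise trivial inclusions.

*Proof.* Identify $\varphi\in P^J$ with the finite set $\{(j,x):x\in\varphi(j)\}$. Then $P^J$ is a lattice, and (C1) holds in $\mathbb D(J)$. By Lemma 2.2, it suffices to check (C2).

Take $\varphi\subset\varepsilon$ and $u\colon F\varphi\to G$. Enumerate $J$ with smaller elements first. Suppose $u$ is invertible at all elements preceding $j$ in this enumeration. Use (C2) to realize $u_j$ by an inclusion $\varphi(j)\subset B$, with $B\setminus\varphi(j)$ disjoint from all values of $\varphi$ and $\varepsilon$.

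Let $\beta$ equal $B$ on $J_{\ge j}$ and $\emptyset$ elsewhere. Then
$$F\beta=j_!FB,\qquad F(\varphi\cap\beta)=j_!F(\varphi(j)).$$
So $FB\cong G_j$ gives a map $F\beta\to G$ that agrees with $u$ on $F(\varphi\cap\beta)$. The two maps extend to $F(\varphi\cup\beta)\to G$. This map is invertible at $j$ and at all preceding elements. Replace $\varphi$ by $\varphi\cup\beta$ and continue. ∎

*Attaching cells.* Let $I$ be a finite poset, $P(I)$ its lattice of sieves, and $X\in\mathbb D(I)$. The left Kan extension of $X$ along $i\mapsto I_{\le i}$ has value $\operatorname{hocolim}_SX$ at $S\in P(I)$. It sends union squares to cocartesian squares. Indeed, this is evident for the objects $i_!G$, which generate $\mathbb D(I)$ as a triangulated category.

Given a sieve $S$ and $u\colon\operatorname{hocolim}_SX\to G$, form $I'$ by adjoining an element $a$ above exactly $S$. Let $j\colon I\to I'$ be the inclusion, and let $X'$ be a homotopy pushout of
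$$j_!X\leftarrow a_!a^*j_!X\xrightarrow{a_!u}a_!G. \tag{4}$$
Then $j^*X'\cong X$, and the inclusion $S\subset S\cup\{a\}$ realizes $u$.

**Proposition 5.2.** Statements (A) and (B) of Proposition 4.2 hold for strong stable derivators on finite posets, with $\mathbb D_{\mathcal C}$ in place of $\tau\mathcal C$.

*Proof.* Let $\mathbb D(e)$ be countable. Attach cells one at a time, treating each pair $(S,u)$ infinitely often. This gives compatible objects of $\mathbb D(P_n)$ for an increasing sequence of finite lattices $P_n$. By Yoneda, they define a coherent cell system $yP\to\mathbb D$, where $P=\bigcup P_n$.

Put $\mathcal C=P[W^{-1}]$. By Section 2, $yP\to\mathbb D_{\mathcal C}$ is a coherent cell system with the same trivial inclusions. By Lemma 5.1, both $\mathbb D$ and $\mathbb D_{\mathcal C}$ are the levelwise localization of $yP$. This proves (A).

For any such $P$ and any $\mathcal D$, the map
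$$\operatorname{Map}(P,\mathcal D)\to\operatorname{Map}(yP,\mathbb D_{\mathcal D}) \tag{5}$$
is the limit of the 1-truncation maps of the spaces $\operatorname{Map}(P_n,\mathcal D)$. Its fibres are sequential limits of simply connected spaces. So they are nonempty and connected.

Now let $h\mathcal C$ be countable. By (5), a coherent cell system in $\mathbb D_{\mathcal C}$ lifts to a functor $P\to\mathcal C$. By Remark 2.6, $P[W^{-1}]\simeq\mathcal C$. By Lemma 5.1, the exact morphisms $\mathbb D_{\mathcal C}\to\mathbb D_{\mathcal D}$ form a union of components of the target of (5). By Remark 2.6, its preimage is $\operatorname{Map}^{\rm ex}(\mathcal C,\mathcal D)$. This proves (B). ∎

## 6. Proof of Theorems A and B(1)

Let $\mathcal K$ be the (2,1)-category of small towers, or of small strong stable derivators on finite posets. In both cases write $\tau$ for the functor from small stable ∞-categories to $\mathcal K$. It preserves filtered colimits, since $h\operatorname{Fun}(J,-)$ does for every finite poset $J$. By dévissage, every term of an object of $\mathcal K$ has size at most that of its base.

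An object of $\mathcal K$ of size $\aleph_{n+1}$ is the colimit of a continuous $\omega_{n+1}$-chain of objects of size at most $\aleph_n$. To see this, regard it as a structure of cardinality $\aleph_{n+1}$ in a countable many-sorted language. The axioms are first order, so the Löwenheim–Skolem theorem supplies a chain of elementary substructures. The transition functors need not be full.

The same holds for a stable ∞-category with $|h\mathcal C|=\aleph_{n+1}$. A minimal quasi-category modelling it has $\aleph_{n+1}$ simplices. Add to its structure choices of a zero object, pushouts and pullbacks. Being a finite limit or colimit diagram is a conjunction of first-order lifting conditions. So elementary substructures are stable, and their inclusions are exact.

*Lifting morphisms.* The countable case is statement (B). Let $|h\mathcal C|=\aleph_1$, and write $\mathcal C=\operatorname{colim}_{\alpha<\omega_1}\mathcal C^\alpha$ as above. The space of lifts of $f\colon\tau\mathcal C\to\tau\mathcal D$ is $\lim_\alpha\mathcal L_\alpha$, where $\mathcal L_\alpha$ is the space of lifts of the restriction to $\tau\mathcal C^\alpha$.

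By (B), each $\mathcal L_\alpha$ is nonempty and connected. Construct a point of the limit by transfinite recursion. At successor steps, the homotopy fibres of $\mathcal L_{\alpha+1}\to\mathcal L_\alpha$ are nonempty. At limit steps, $\mathcal L_\lambda=\lim_{\alpha<\lambda}\mathcal L_\alpha$. So $f$ lifts. A lift of an equivalence is an equivalence, which gives uniqueness.

*Lifting objects.* We use the following implication.

> (†) Suppose all objects of $\mathcal K$ of size at most $\aleph_n$ lift along $\tau$. Suppose also that all morphisms $\tau\mathcal C\to\tau\mathcal D$ between objects of this size lift. Then all objects of size $\aleph_{n+1}$ lift.

Indeed, write the object as the colimit of a continuous chain, and lift the chain recursively. At a successor step, lift the next object and then the next morphism. At a limit step, take the colimit. The colimit of the lifted chain is the required lift.

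Starting from (A), apply (†) with $n=0$ and then with $n=1$. ∎

## 7. Proof of Theorem B(2)

Let $\mathbb D$ be defined on all small categories. Let $T\subset\mathbb D(e)$ be an essentially small full triangulated subcategory.

Construction (4) now works for infinite posets with finite principal sieves. It also works with a discrete set of new elements in place of $a$. Start with the empty poset. At each of $\omega$ stages, attach a cell for every finite sieve $S$ and every map from $\operatorname{hocolim}_SX$ to an object in a skeleton of $T$. We obtain compatible objects $X_n\in\mathbb D(I_n)$.

Let $I=\bigcup I_n$. The telescope of the left Kan extensions of the $X_n$ to $I$ restricts to $X_n$ on each $I_n$. Its left Kan extension to the lattice $P$ of finite sieves is an object $F\in\mathbb D(P)$, whose underlying diagram is a cell system in $T$.

By Theorem 2.1, $\mathcal C=P[W^{-1}]$ enhances $T$. This proves the first assertion. Applied to the derivator of an Ind-completion, it also proves the converse of Theorem 2.1.

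The homotopy category of a presentable stable ∞-category is known to be well generated. Conversely, suppose $\mathbb D(e)$ is $\alpha$-compactly generated, and take $T$ to be its category of $\alpha$-compact objects. We use the following results.

- The category $T$ is essentially small, generates $\mathbb D(e)$, and has $\alpha$-small coproducts. Let $\mathcal A$ be the abelian category of functors $T^{\rm op}\to\mathrm{Ab}$ preserving $\alpha$-small products. The restricted Yoneda functor $\mathbb D(e)\to\mathcal A$ preserves coproducts. Well generated categories satisfy Brown representability [Ne, Chapters 6 and 8].
- Every object of $\mathbb D(P)$ extends to a cocontinuous morphism from the derivator of presheaves of spaces on $P$ [Ci, Corollary 3.26].
- A cocontinuous morphism from the derivator of a left proper cellular model category factors cocontinuously through the left Bousfield localization at any set of maps that it inverts (Cisinski; see [Ta, §4]).

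Since $h\mathcal C\simeq T$, the stable ∞-category $\mathcal C$ has $\alpha$-small colimits. The presentable stable ∞-category $\mathcal E=\operatorname{Ind}_\alpha\mathcal C$ consists of the presheaves on $\mathcal C$ that send these colimits to limits.

So $\mathcal E$ is obtained from presheaves on $P$ by inverting first $W$, and then the comparison maps for $\emptyset$, union squares and $\alpha$-small coproducts. The extension of $F$ inverts all of these. We obtain a cocontinuous morphism $H\colon\mathbb D_{\mathcal E}\to\mathbb D$ extending $h\mathcal C\simeq T$.

The category $h\mathcal E$ is also $\alpha$-compactly generated, by $h\mathcal C$. So its restricted Yoneda functor to $\mathcal A$ preserves coproducts too. Hence the objects $Z$ for which
$$\operatorname{Hom}(C,Z)\to\operatorname{Hom}(HC,HZ)$$
is bijective for all $C\in\mathcal C$ form a localizing subcategory. It contains $\mathcal C$, so it is everything. Dévissage in the first variable shows that $H_e$ is fully faithful.

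For any small $J$, the objects $j_!Z$ generate $\mathbb D_{\mathcal E}(J)$. By adjunction and dévissage, $H_J$ is fully faithful. It has a right adjoint by Brown representability. The cone of the counit is right orthogonal to all $j_!G$ with $G\in T$. So all its values vanish, and it is zero. Thus $H_J$ is an equivalence. ∎

## 8. Proof of Theorem C

### An obstruction class

Let $k=\mathbb Q$ and $\Lambda=\omega_3$. Consider diagrams $\Lambda^{\rm op}\to\mathrm{Vect}_k$. Let $M_\alpha$ be the projective diagram represented by $\alpha$. Take the bar resolution of the constant diagram:
$$\cdots\to N_1\to N_0\to\underline k\to0,\qquad N_j=\bigoplus_{\alpha_0<\dots<\alpha_j}M_{\alpha_0}.$$
Put $Z_j=\operatorname{coker}(N_{j+1}\to N_j)$. Then $Z_0=\underline k$, and there are exact sequences
$$0\to Z_{j+1}\to N_j\to Z_j\to0. \tag{6}$$

Mitchell's theorem [Mi] says that the constant inverse system over a directed set of cofinality $\aleph_n$ has projective dimension $n+1$. So $\underline k$ has projective dimension 4, and (6) does not split for $j=3$. Equivalently, the image
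$$\kappa\in{\lim}^4Z_4=\operatorname{Ext}^4(\underline k,Z_4)$$
of $1\in\lim Z_0$ under the four connecting maps is nonzero.

### The derivator

Consider the following non-full $k$-linear category of diagrams. Its objects are the $M_\alpha$ and $N_0,\dots,N_3$. Its morphisms are all maps out of the $M_\alpha$, together with the scalar multiples of the identities and differentials of the $N_j$. Let $\mathcal B$ be the stable ∞-category of bounded complexes over its additive envelope. Then $|h\mathcal B|=\aleph_3$.

Let $N=(N_3\to\dots\to N_0)\in\mathcal B$. The space $\operatorname{Map}(M_\beta,N)$ has $\pi_0=k$ and $\pi_3=Z_4(\beta)$, and no other nonzero homotopy groups.

In the right fibration $\Lambda\times_{\mathcal B}\mathcal B_{/N}\to\Lambda$, keep the components corresponding to $1\in k$. This gives a right fibration $\widetilde\Lambda\to\Lambda$ with 2-connected fibres. The nonempty mapping spaces of $\widetilde\Lambda$ are therefore simply connected. Hence **every functor from $\widetilde\Lambda$ to a (2,1)-category factors through $\Lambda$.**

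For $E\in\mathcal B$, let $\mathcal B_E$ be the comma ∞-category of triples
$$(B\in\mathcal B,\ U\in\operatorname{Perf}k,\ B\to U\otimes E).$$
It is stable, has size $\aleph_3$, and is covariantly functorial in $E$. It naturally contains $\mathcal B$ as the full subcategory where $U=0$.

Send a point $M_\beta\to N$ of $\widetilde\Lambda$ to its cofibre $E_\beta$, and then to the derivator of $\mathcal B_{E_\beta}$ on finite direct categories. This is a functor to the (2,1)-category of derivators under $\mathbb D_{\mathcal B}$, so it factors through $\Lambda$.

Let $\mathbb D$ be the resulting filtered 2-colimit. The transition morphisms are exact, so they commute with all Kan extensions in this domain. Each axiom of a strong stable derivator involves only finitely many objects and morphisms at a time. Therefore $\mathbb D$ is a strong stable derivator. Its base $T$ has size $\aleph_3$ and contains $h\mathcal B$ as a full triangulated subcategory.

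The object $M^\beta=(N,k,N\to E_\beta)$ has a canonical map to $N$. On mapping spectra from any $B\in\mathcal B$, this map is identified with
$$\operatorname{map}(B,M_\beta)\to\operatorname{map}(B,N).$$
The transition functors preserve the arrows $M^\beta\to N$. We therefore get an arrow $M\to N$ in $T$ such that, for all $\alpha$,
$$T(M_\alpha,\Sigma^nM)=0\quad(n\ne0),\qquad T(M_\alpha,M)\xrightarrow{\ \sim\ }T(M_\alpha,N)=k. \tag{7}$$

### Nonexistence of an enhancement

Suppose $T\simeq h\mathcal C$ as triangulated categories. The mapping spaces between the $M_\alpha$ in $\mathcal C$ are discrete. So $\alpha\mapsto M_\alpha$ lifts to a functor $\Lambda\to\mathcal C$. This gives an exact functor
$$r\colon\mathcal C\to\operatorname{Fun}(\Lambda^{\rm op},\mathrm{Sp}),\qquad r(X)(\alpha)=\operatorname{map}(M_\alpha,X).$$
Identify diagrams of abelian groups with the heart of the target. On the heart, $\pi_{-n}\lim=\lim^n$.

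We have $r(N_j)=N_j$. By (7), $r(M)=\underline k$, and $r(M)\to r(N)$ is an isomorphism on $\pi_0$. In particular, $1\in\lim Z_0$ lifts to $\pi_0\lim r(N)$.

Let $S_j=(N_3\to\dots\to N_j)$, with $N_j$ in degree zero. Thus $S_0=N$ and $S_3=N_3$. Each $r(S_j)$ is connective. So the natural surjection $H_0(S_j)\to Z_j$ determines a unique homotopy class $q_j\colon r(S_j)\to Z_j$.

For $j\le2$, the maps $(q_{j+1},1,q_j)$ form a morphism from the triangle
$$r(S_{j+1})\to N_j\to r(S_j)\to\Sigma r(S_{j+1})$$
to the triangle of (6). Indeed, the first square commutes on $\pi_0$, hence commutes. Any completion to a morphism of triangles agrees with $q_j$ on $\pi_0$, hence equals $q_j$.

Since $1$ lifts to $\pi_0\lim r(S_0)$, its image in $\lim^3Z_3$ comes from
$$\pi_{-3}\lim r(S_3)={\lim}^3N_3 .$$
The next connecting map therefore kills it. So $\kappa=0$, a contradiction.

Thus $T$ has no enhancement, although it is the base of $\mathbb D$ and of the tower $\mathbb D([1]^n)$. This proves that the bound $\aleph_2$ for existence is optimal.

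Finally, if all morphisms between enhanced towers, or between enhanced derivators, of size at most $\aleph_2$ lifted, then (†) would give an enhancement of $T$. So the bound $\aleph_1$ for lifting morphisms is optimal as well. ∎

## References

- [Ar] K. Arlin, *A higher Whitehead theorem and the embedding of quasicategories in prederivators*, arXiv:1612.06980.
- [CL] X.-W. Chen, J. Le, *Recollements, comma categories and morphic enhancements*, arXiv preprint, 2019.
- [CKN] J. D. Christensen, B. Keller, A. Neeman, *Failure of Brown representability in derived categories*, Topology 40 (2001).
- [Ci] D.-C. Cisinski, *Propriétés universelles et extensions de Kan dérivées*, Theory Appl. Categ. 20 (2008).
- [FKR] D. Fuentes-Keuthan, M. Kędziorek, M. Rovelli, *A model structure on prederivators for (∞,1)-categories*, arXiv:1810.06496.
- [Gr] M. Groth, *Derivators, pointed derivators and stable derivators*, Algebr. Geom. Topol. 13 (2013).
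- [HA] J. Lurie, *Higher Algebra*, 2017.
- [Ka] D. Kaledin, *How to enhance categories, and why?*, arXiv:2409.18378.
- [Ke1] B. Keller, *Derived categories and universal problems*, Comm. Algebra 19 (1991).
- [Ke2] B. Keller, Appendix C to H. Krause, *Completing perfect complexes*, Math. Z. 296 (2020).
- [Mi] B. Mitchell, *The cohomological dimension of a directed set*, Canad. J. Math. 25 (1973).
- [MSS] F. Muro, S. Schwede, N. Strickland, *Triangulated categories without models*, Invent. Math. 170 (2007).
- [Ne] A. Neeman, *Triangulated Categories*, Ann. of Math. Stud. 148, 2001.
- [Qu] D. Quillen, *Higher algebraic K-theory I*, Lecture Notes in Math. 341, 1973.
- [Re] O. Renaudin, *Plongement de certaines théories homotopiques de Quillen dans les dérivateurs*, J. Pure Appl. Algebra 213 (2009).
- [RV] A. Rizzardo, M. Van den Bergh, *A k-linear triangulated category without an enhancement*, Ann. of Math. 191 (2020).
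- [Ta] G. Tabuada, *Higher K-theory via universal invariants*, Duke Math. J. 145 (2008).
- [Zh] C. Zhang, *A nontopological triangulated category which is θ-dg enhanced*, arXiv:2610.25198.
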